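\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\PSD}{\mathcal{P}_{n+1,2d}}
\newcommand{\SOS}{\Sigma_{n+1,2d}}
\DeclareMathOperator{\conv}{conv}

\begin{document}

\title[Spectrahedral Shadows up to Relative Error]{Spectrahedral Shadows up to Relative Error: The Sharp Cost of the Helton--Nie Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Outside the cases of Hilbert's 1888 Theorem, the cone $\PSD$ of positive semi-definite forms is not a spectrahedral shadow, so the Helton--Nie conjecture fails. We determine what it costs to repair the conjecture when a relative error $\eps$ is allowed in each coordinate. In the worst case the cost is $\exp(\Theta(\eps^{-1/4}))$.

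Firstly, every convex semialgebraic set, bounded or not, is approximated from inside in this sense by a spectrahedral shadow of size $\exp(O(\eps^{-1/4}))$, uniformly in semialgebraic families. Secondly, for $n\geq3$ and $d\geq2$, every such approximation of $\PSD$ needs a single matrix inequality of size $\exp(\Omega(\eps^{-1/4}))$, however many inequalities are used. In these cases the optimum is attained, up to the constant in the exponent, by the forms that become sums of squares under the substitutions $X_i\mapsto\pm X_i^N$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{General Overview}
Let $\SOS\subseteq\PSD$ be the cones of sums of squares (SOS) and of positive semi-definite (PSD) real forms of degree $2d$ in $n+1$ variables. By Hilbert \cite{Hilbert}, they coincide precisely when $n=1$, or $d=1$, or $(n+1,2d)=(3,4)$. These are the \emph{Hilbert cases}. The smaller cone is always a spectrahedral shadow, and hence accessible to semidefinite programming.

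Nemirovski \cite{Nem} asked whether all convex semialgebraic sets are spectrahedral shadows, and Helton and Nie \cite{HN} conjectured that they are. Scheiderer \cite{Sch} showed that $\PSD$ is a counterexample in every non-Hilbert case. Later counterexamples include copositive cones \cite{BKT} and, according to a recent preprint \cite{OAI}, hyperbolicity cones. Our starting point is the work of Goel, Hess and Kuhlmann \cite{GHK}. They study a filtration from $\SOS$ to $\PSD$ and prove that none of its members other than $\SOS$ is a spectrahedral shadow. This leaves open how close to $\PSD$, or to any other convex semialgebraic set, a spectrahedral shadow of given size can come.

For a compact set and an absolute error, polytopes already give approximations. We use the error model of floating-point arithmetic instead: each coordinate may change by a fraction $\eps$ of its own value. An approximation must then be accurate at infinitely many scales at once. No polyhedron achieves this even for $\{(x,y)\mid x\geq0,\ y\geq x^2\}$. Our question is:
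\begin{center}
($Q$) \emph{How large must a spectrahedral shadow be in order to approximate\\ a convex semialgebraic set with relative error $\eps$?}
\end{center}

Two earlier results are closest to ($Q$). Allamigeon, Gaubert and Skomra \cite{AGS} proved that convex semialgebraic sets and spectrahedral shadows over Puiseux series have the same images under the valuation. This controls the order of magnitude of each coordinate, but not its leading coefficient. Bodirsky, Kummer and Thom \cite{BKT} proved that the non-negative polynomials with a given support form a spectrahedral shadow if and only if one substitution $X_i\mapsto X_i^N$ makes all of them SOS. Such substitutions were used by Reznick \cite{Rez} for forms derived from the arithmetic-geometric inequality. For the Horn form no exponent works \cite{PR}. For lower bounds on the block size of exact representations see \cite{Fawzi,Ave}, and for lower bounds with absolute error in growing dimension see, for instance, \cite{GHR}.

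We answer ($Q$) by matching upper and lower bounds of the form $\exp(\Theta(\eps^{-1/4}))$. The exponential arises because $r$ real exponentials with bounded exponents can reproduce frequencies up to about $\log r$, and no more. The exponent $1/4$ arises because non-negative quadratic polynomials are SOS, while non-negative quartics need not be.

\subsection{Preliminaries}
Throughout, $0<\eps\leq\frac12$. The letters $c,C$ denote positive constants which may change from line to line.

\subsubsection*{\textbf{Relative Error}}
For $K\subseteq\R^n$, we set
\begin{align*}
K[\eps]&:=\{(\lambda_1x_1,\ldots,\lambda_nx_n)\mid x\in K,\ |\lambda_i-1|\leq\eps\},\\
K^\eps&:=\{x\in\R^n\mid\{x\}[\eps]\subseteq K\}.
\end{align*}
Spaces of polynomials carry the monomial basis. For a Laurent polynomial $f=\sum c_aX^a$, let $|f|:=\sum|c_a|X^a$. Then
$$\PSD^\eps=\{f\mid f(x)\geq\eps\,|f|(|x_0|,\ldots,|x_n|)\text{ for all }x\in\R^{n+1}\}.$$
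This cone is invariant under rescaling of the variables. Every positive definite form lies in it for some $\eps$.

\subsubsection*{\textbf{Spectrahedral Shadows}}
A \emph{spectrahedral shadow} is a set
$$S=\{x\mid\exists\,y\colon A_1(x,y)\succeq0,\ldots,A_l(x,y)\succeq0\},$$
where the $A_j$ are affine maps to spaces of real symmetric matrices. The \emph{size} of this description is the sum of the orders of the $A_j$. Its \emph{block size} is their maximum.

\subsubsection*{\textbf{Power Substitutions}}
For $N\in\N$, let $\SOS^{(N)}$ consist of the forms $f$ such that $f(\pm X_0^N,\ldots,\pm X_n^N)$ is SOS for every choice of signs. Then
$$\SOS=\SOS^{(1)}\subseteq\SOS^{(N)}\subseteq\SOS^{(NN')}\subseteq\PSD\qquad(N'\in\N).$$
Gram matrices exhibit $\SOS^{(N)}$ as a spectrahedral shadow of size $O(N^n)$, for fixed $n$ and $d$.

\subsection{Structure of the Paper and Main Results}
Sections \ref{sec:one} and \ref{sec:trig} collect the analytic tools. In Section \ref{sec:power}, we combine them into a Positivstellensatz which needs no denominators and is uniform in the coefficients.

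\begin{main}\label{A}
For every finite $\mathcal A\subseteq\Z^k$ there are $q\in\N$ and $C>0$ with the following property. Let $f$ be a Laurent polynomial supported in $\mathcal A$ and non-negative on $\R_{>0}^k$. If $N\geq\exp(C\eps^{-1/4})$ is a multiple of $q$, then $(f+\eps|f|)(X_1^N,\ldots,X_k^N)$ is a sum of squares of Laurent polynomials.
\end{main}

In Section \ref{sec:upper}, we pass from monomials to arbitrary semialgebraic sets and obtain the upper bound for ($Q$).

\begin{main}\label{B}
For every semialgebraic family of subsets of $\R^n$ there is $C>0$ such that each member $X$ admits, for every $\eps$, a spectrahedral shadow $S$ of size at most $\exp(C\eps^{-1/4})$ with
$$X\subseteq S\subseteq\conv X[\eps].$$
In particular, every convex semialgebraic $K$ admits a spectrahedral shadow of size $\exp(O(\eps^{-1/4}))$ between $K^\eps$ and $K$. If $K\subseteq\R^n_{\geq0}$, it also admits one between $K$ and $K[\eps]$.
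\end{main}

In Section \ref{sec:lower}, we show that this is best possible, even if only the largest block is counted.

\begin{main}\label{C}
Set $h:=2$ if $n\geq3$, $d\geq2$, and $h:=3$ if $n=2$, $d\geq3$. There is $c>0$ such that, for all small $\eps$, every description of a spectrahedral shadow $S$ with $\PSD^\eps\subseteq S\subseteq\PSD$ has block size at least $\exp(c\,\eps^{-1/(2h)})$.
\end{main}

Let $s(\eps)$ and $r(\eps)$ be the least size and the least block size of a spectrahedral shadow between $\PSD^\eps$ and $\PSD$. Let $N(\eps)$ be the least $N$ with $\PSD^\eps\subseteq\SOS^{(N)}$. Together, the bounds give a quantitative form of Hilbert's theorem.

\begin{main}\label{D}
Fix $n,d\geq1$ and let $\eps\to0$.
\begin{enumerate}
\item In the Hilbert cases, $s(\eps)$, $r(\eps)$ and $N(\eps)$ stay bounded.
\item If $n\geq3$ and $d\geq2$, each of them is $\exp(\Theta(\eps^{-1/4}))$.
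\item If $n=2$ and $d\geq3$, each of them lies between $\exp(c\,\eps^{-1/6})$ and $\exp(C\eps^{-1/4})$.
\end{enumerate}
\end{main}

We do not determine the exponent in case (3).

\section{Exponential Sums in One Variable}\label{sec:one}

The two lemmas of this section show that $r$ exponents resolve frequencies of order $\log r$, and no higher ones. The first uses Blaschke products, as in classical proofs of M\"untz-type theorems (see \cite{BE}). The second is a relative of the logarithmic Markov--Bernstein inequality of Nevai and Totik \cite{NT}.

A \emph{window} is a compact interval $W=[\alpha,\beta]$. We set $\omega_W(t):=e^{\alpha t}+e^{\beta t}$ and write $\mathcal E_N(W)$ for the complex span of the functions $e^{\theta t}$ with $\theta\in W\cap\frac1N\Z$.

\begin{lem}\label{lem:muntz}
Let $\alpha,\beta\in\frac1N\Z$ with $m:=(\beta-\alpha)N\geq2$, and let
$$g(t)=e^{(\alpha+\beta)t/2}\int e^{\ii\tau t}\gamma(\tau)\,d\tau,\qquad\gamma\in L^1(\R).$$
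Then some $p\in\mathcal E_N(W)$ satisfies, with an absolute constant $C$,
$$|g-p|\leq C\,\omega_W\int|\gamma(\tau)|\exp\Bigl(-\frac m2e^{-\pi|\tau|/(\beta-\alpha)}\Bigr)d\tau .$$
\end{lem}

\begin{proof}
After shifting and rescaling the exponents, $W=[0,1]$ and $N=m$. Consider
$$B(w):=\prod_{j=1}^{m-1}\frac{\sin\frac\pi2(w-j/m)}{\sin\frac\pi2(w+j/m)}.$$
On the strip $0\leq\operatorname{Re}w\leq1$, this function is holomorphic and has only the simple zeros $j/m$. We use $2|\sin\frac\pi2(\sigma+\ii\tau)|^2=\cosh\pi\tau-\cos\pi\sigma$. It shows that $|B|=1$ on both boundary lines and that $|B|\to1$ at infinity. For $\zeta=\frac12+\ii\tau$, it gives
$$|B(\zeta)|^2=\prod_{j}\frac{\cosh\pi\tau-\sin(\pi j/m)}{\cosh\pi\tau+\sin(\pi j/m)}\leq\exp\Bigl(-\frac{2\cot(\pi/2m)}{\cosh\pi\tau}\Bigr)\leq\exp\bigl(-me^{-\pi|\tau|}\bigr).$$
For $\tau\neq0$, integrate
$$\frac{B(\zeta)\,e^{(w-\zeta)^2}e^{wt}}{B(w)\,(w-\zeta)}$$
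along the boundary of the strip. The integral is at most $C|B(\zeta)|(1+e^t)$ in modulus. The residue at $\zeta$ is $e^{\zeta t}$. The remaining residues add up to some $-p_\tau\in\mathcal E_m(W)$, whose coefficients are bounded in $\tau$. Hence $p:=\int p_\tau\gamma(\tau)\,d\tau$ is as required.
\end{proof}

\begin{lem}\label{lem:decay}
Let $g$ be a linear combination of $r$ functions $e^{\lambda_jt}$ with $\lambda_j\in[-\frac12,\frac12]$, and let $G$ be the Fourier transform of $g(t)/\cosh t$. Then
$$|G(\xi)|^2\leq\pi e^2r^3e^{-\pi|\xi|}\int|G|^2\qquad\text{whenever }\pi|\xi|\geq\log r .$$
\end{lem}

\begin{proof}
By symmetry, let $\xi\leq0$. The transform of $e^{\lambda t}/\cosh t$ is $\pi/\cosh\frac\pi2(\xi+\ii\lambda)$. With $w=e^{\pi\xi}$, we thus have $G=w^{1/2}p(w)/D(w)$, where $\deg p<r$ and $D(w)=\prod_j(1+e^{\ii\pi\lambda_j}w)$. On $[0,1/r]$ we have $1\leq|D|\leq e$. Expanding $p$ in the Legendre polynomials of this interval yields
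$$\max_{[0,1/r]}|p|^2\leq r^3\int_0^{1/r}|p|^2dw\leq e^2r^3\int_0^\infty|p/D|^2dw=\pi e^2r^3\int|G|^2d\xi .$$
Since $|G|^2\leq w|p(w)|^2$ for $w\leq1/r$, the claim follows.
\end{proof}

\section{Sums of Squares of Trigonometric Polynomials}\label{sec:trig}

The exponent $1/4$ enters through Proposition \ref{prop:trig}. It rests on the decomposition of Fefferman and Phong \cite{FP}. We repeat their argument in order to record the estimates that we need.

A family of functions is \emph{bounded in $C^\infty$} if each derivative is bounded uniformly over the family. We call $g\in C^\infty(\R^p)$ \emph{$K$-tame} if every $x$ has a radius $\rho\in(0,1]$ such that
$$|\nabla^jg|\leq K\rho^{2-j}\quad\text{on }B(x,\rho)\text{ for }0\leq j\leq4 .$$
Tameness is preserved by $g\mapsto\sigma^2g(\cdot/\sigma)$ for $0<\sigma\leq1$. Up to a change of $K$, it is also preserved by multiplication with functions from a bounded family.

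\begin{lem}\label{lem:FP}
Let $F$ range over strictly positive functions on a ball in $\R^p$, and $\chi$ over functions supported in a smaller concentric ball. Assume that both families are bounded in $C^\infty$. Then there is $K$ such that each $\chi^2F$ is a finite sum of squares of $K$-tame functions supported in $\operatorname{supp}\chi$, with no point lying in more than $K$ of the supports.
\end{lem}

\begin{proof}
We use induction on $p$, the case $p=0$ being trivial. We may assume $|\nabla^jF|\leq1$ for $j\leq4$. Set $\rho(x):=\max_{j\leq3}|\nabla^jF(x)|^{1/(4-j)}\in(0,1]$. Taylor's formula gives $\rho(x')\leq C(\rho(x)+|x-x'|)$. Hence $\rho(x')$ and $\rho(x)$ are comparable for $|x-x'|\leq c\rho(x)$.

For $x$ in the smaller ball, the functions $G(y):=\rho(x)^{-4}F(x+\rho(x)y)$ are bounded in $C^\infty$ on a fixed ball, and $\max_{j\leq3}|\nabla^jG(0)|=1$. A limit $G_0$ of such functions is non-negative, so there are two cases.

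\noindent\underline{Case 1}: $G_0(0)>0$. Then, near $0$, every $G$ close to $G_0$ is the square of a smooth function $H$.

\noindent\underline{Case 2}: $G_0$ and $\nabla G_0$ vanish at $0$. Then $\nabla^2G_0(0)\neq0$, since otherwise the cubic term would vanish too. After a rotation, $\partial_1^2G_0(0)>0$. For $G$ close to $G_0$, solve $\partial_1G=0$ for $y_1$ and expand about this solution. Near $0$, this gives $G=H^2+G_1(y_2,\ldots,y_p)$ with $H,G_1$ smooth and $G_1>0$.

By compactness, every $G$ has one of these two forms on a fixed small ball $B(0,c)$, with $H$ and $G_1$ bounded in $C^\infty$. Choose a maximal disjoint family of balls $B(x_\nu,c'\rho(x_\nu))$ centred in $\operatorname{supp}\chi$, where $c'$ is much smaller than $c$. The balls of radius $c\rho(x_\nu)/4$ cover $\operatorname{supp}\chi$, and their doubles have bounded overlap. Thus $\chi^2=\sum\chi_\nu^2$, where the functions $\chi_\nu(x_\nu+\rho(x_\nu)y)$ are bounded in $C^\infty$ and supported in $B(0,c/2)$.

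In the variable $y$, the function $\chi_\nu H$ is tame. To $G_1$ we apply the inductive assumption, with a cutoff equal to $1$ on the ball of radius $c/2$, and we multiply the resulting functions by $\chi_\nu$. Scaling back completes the proof.
\end{proof}

Fix an even Schwartz function on $\R$ whose Fourier transform is real, supported in $[-1,1]$ and equal to $1$ near $0$. Let $\varphi$ be its $p$-fold tensor power. For $g$ on $(\R/2\pi\Z)^p$, set $g^R:=g*R^p\varphi(R\,\cdot)$. This is a trigonometric polynomial of degree at most $R$ in each variable.

\begin{prop}\label{prop:trig}
Let $F$ range over a family of non-negative functions on $(\R/2\pi\Z)^p$ that is bounded in $C^\infty$. There are $C$ and $K_0$ such that, for $R\geq1$, the function $F^R+CR^{-4}$ is a sum of squares of real trigonometric polynomials of degree at most $K_0R$.
\end{prop}

\begin{proof}
Lemma \ref{lem:FP} and a partition of unity give $F+R^{-4}=\sum g_\nu^2$, with $K$-tame periodic $g_\nu$ whose supports have bounded overlap. Fix $x$ and $\nu$, and let $\rho$ be the corresponding radius. The cubic Taylor polynomial of $g_\nu$ at $x$ differs from $g_\nu(x+y)$ by at most $C|y|^4/\rho^2$. For $|y|\leq\rho$ this is Taylor's formula. For $|y|\geq\rho$ it follows from $|\nabla^2g_\nu|\leq K$ on $\R^p$ and $|\nabla^3g_\nu(x)|\leq K/\rho$.

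All moments of $\varphi$ of positive order vanish. Therefore $|g_\nu|\,|g_\nu-g_\nu^R|\leq CR^{-4}$. Moreover, the vector $(g_\nu)_\nu$ has bounded second derivatives in the Euclidean norm, so $\sum_\nu|g_\nu-g_\nu^R|^2\leq CR^{-4}$. It follows that
$$v:=F^R-\sum_\nu(g_\nu^R)^2$$
has degree at most $2R$ and satisfies $\|v\|_\infty\leq CR^{-4}$.

Let $\mathcal J$ be a Jackson kernel, that is, a square of degree at most $K_0R$ with integral $1$ and first absolute moment at most $C/(K_0R)$. For large $K_0$, Bernstein's inequality shows that convolution with $\mathcal J$ differs from the identity by at most $\frac12$ in norm on polynomials of degree at most $2R$. Hence $v=\mathcal J*v'$ with $\|v'\|_\infty\leq2\|v\|_\infty$. Then $v+2\|v\|_\infty=\mathcal J*(v'+2\|v\|_\infty)$ is a sum of squares.
\end{proof}

\section{Sums of Squares after a Power Substitution}\label{sec:power}

We now prove Theorem \ref{A}. A functional that is non-negative on squares is extended, approximately, to products of smooth functions of ratios of the terms of $f$. This allows us to cut $f$ into pieces to which Proposition \ref{prop:trig} applies. The exponents must stay inside the Newton polytope throughout, which is the purpose of the frames in Step 1.

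Write $X=e^z$ and let $c_iX^{a_i}$, $i\in I$, be the non-zero terms of $f$. With $x_i(z):=a_i\cdot z+\log|c_i|$ and signs $s_i$, we have
$$f=\sum_{i\in I}s_ie^{x_i},\qquad M:=|f|=\sum_{i\in I}e^{x_i}.$$
Let $R$ be large, let $T:=\lceil4\log R\rceil$, and let $N$ be a multiple of $q$ with $\log N\geq C_1R$. Let $\mathcal Q$ be the cone of sums of squares in $\R[e^{\pm z_1/2N},\ldots,e^{\pm z_k/2N}]$. It suffices to prove
\begin{equation}\label{goal}
f+CR^{-4}M\in\mathcal Q .
\end{equation}
Theorem \ref{A} then follows on taking $R$ of order $\eps^{-1/4}$ and doubling $q$.

All constants in this section depend only on $\mathcal A$. A quantity is \emph{moderate} if it is $O(R^j)$ for some $j$, and \emph{negligible} if it is $O(R^{-j})$ for every $j$. Thus $e^{CT}$ is moderate. We write $\approx$ and $\lessapprox$ for $=$ and $\leq$ up to negligible errors. Only finitely many rational numbers, determined by $\mathcal A$, will occur as endpoints of windows or as shifts of exponents. We let $q$ be a common denominator of these.

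\subsection*{Step 1: Frames}
Let $E$ be the space of all $g$ with $\lambda M\pm g\in\mathcal Q$ for some $\lambda$. Apply the Hahn--Banach theorem to the sublinear function $g\mapsto\inf\{\lambda\mid\lambda M-g\in\mathcal Q\}$ on $E$. It reduces \eqref{goal} to the inequality
\begin{equation}\label{goal2}
L(f)\geq-CR^{-4}
\end{equation}
for every linear $L\colon E\to\R$ with $L(M)=1$ and $L\geq0$ on $E\cap\mathcal Q$. We fix such an $L$ and extend it to the complexification of $E$.

An \emph{edge} is a two-element subset $e=\{i,l\}$ of $I$. If it is oriented from $i$ to $l$, we set $\ell_e:=x_l-x_i$. Reversing an edge reflects all functions and windows attached to it. A \emph{frame at $j\in I$} is a family of windows $W_e$ such that, for all $\theta\in\prod_eW_e$, the formal expression $x_j+\sum_e\theta_e\ell_e$ is a convex combination of the $x_i$.

Given a frame and $p_e\in\mathcal E_N(W_e)$, let $P:=e^{x_j}\prod_ep_e(\ell_e)$. We claim that $L(P)$ is defined and that
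\begin{equation}\label{product}
\begin{aligned}
&L(P)\geq0&&\text{if all }p_e\geq0,\\
&|L(P)|\leq C\textstyle\prod_e\delta_e&&\text{if all }|p_e|\leq\delta_e\omega_{W_e}.
\end{aligned}
\end{equation}
Indeed, a non-negative $p_e$ is SOS in $e^{\pm t/2N}$, being univariate. For the second assertion, we may take the $p_e$ real. Then $\prod\delta_e\omega_{W_e}\pm\prod p_e$ is a positive combination of products of the non-negative functions $\delta_e\omega_{W_e}\pm p_e$. Finally, $e^{x_j}\prod\omega_{W_e}(\ell_e)$ is a sum of terms $e^{\sum\gamma_ix_i}$ with convex weights $\gamma_i\in\frac1q\Z$. Each satisfies $M-e^{\sum\gamma_ix_i}\in\mathcal Q$, because the arithmetic-geometric inequality has an SOS certificate \cite{Hur}.

Call $g$ \emph{approximable in $W$} if $\sup|g|/\omega_W$ is moderate and $\sup|g-p|/\omega_W$ is negligible for some $p\in\mathcal E_N(W)$. If each $g_e$ is approximable in $W_e$, with approximant $p_e$, we define the \emph{bracket}
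$$\Bigl\langle e^{x_j}\prod_eg_e\Bigr\rangle:=L\Bigl(e^{x_j}\prod_ep_e(\ell_e)\Bigr).$$
Real factors are given real approximants. By \eqref{product}, the following hold up to negligible errors. The bracket is independent of the approximants and is multilinear. It does not change when the frame is enlarged. It is non-negative on non-negative factors, since we can add a negligible multiple of $\omega_{W_e}$ to $p_e$. Consequently, it is monotone on non-negative factors.

\subsection*{Step 2: Standard Frames}
Fix an even smooth $u\geq0$ with support $[-1,1]$, equal to $1$ near $0$, such that $\sum_{\kappa\in\Z}u(t-\kappa)^2=1$. (The support may be smaller than $[-1,1]$; only the inclusion is used.) Set $u_\kappa:=u(\cdot-\kappa)$ for $|\kappa|<T$. Let $u_T$ equal $u(\cdot-T)$ on $(-\infty,T]$ and $1$ on $[T,\infty)$, and let $u_{-T}(t):=u_T(-t)$. Then $\sum_{|\kappa|\leq T}u_\kappa^2=1$. We use two kinds of factors, where $a\in\{1,2\}$.
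\begin{itemize}
\item \emph{Near factors} are $u_\kappa^a(t)e^{\lambda t}e^{\ii mt}$ with $|\kappa|<T$, $\lambda$ fixed and $|m|\leq2K_0R$. They are approximable in each fixed window of positive length.
\item \emph{Far factors} are $1$ and $u_{\pm T}^a$. They are approximable in $[0,\eta]$ and in $[-\eta,0]$ for each fixed $\eta>0$.
\end{itemize}
Both statements follow from Lemma \ref{lem:muntz}, once $C_1$ is large. For a near factor, the function $\gamma$ has moderate $L^1$-norm and negligible mass outside $|\tau-m|\leq R$. In the window $[0,\eta]$, the same holds with $m=0$ for $u_T^a$ and $1-u_{-T}^a$. The window $[-\eta,0]$ is symmetric.

Suppose that the edges with near factors form a connected graph $\mathcal N$ with vertex set $J\ni j$, where $J=\{j\}$ is allowed. Suppose also that all other edges carry far factors, and that those disjoint from $J$ carry $1$. Edges leaving $J$ are always oriented away from $J$. Let $\Theta$ be the set of $\theta\in\R^{\mathcal N}$ for which all $x_i$, $i\in J$, have positive coefficients in $x_j+\sum\theta_e\ell_e$. This set is open and convex, and it is non-empty since $\mathcal N$ is connected. For rational $\theta\in\Theta$ and small rational $\eta>0$, the windows
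$$W_e:=\begin{cases}[\theta_e-\eta,\theta_e+\eta],&e\in\mathcal N,\\ [-\eta,\eta],&e\subseteq J,\ e\notin\mathcal N,\\ [0,\eta],&e\text{ leaves }J,\\ \{0\},&e\cap J=\emptyset\end{cases}$$
form a frame, which we call \emph{standard}. Up to a negligible error, the bracket does not depend on $\eta$, since these frames are nested. Nor does it depend on $\theta$. To see this, subdivide the segment between two choices so finely that consecutive standard frames, with small $\eta$, lie in a common frame. From now on, brackets are taken in standard frames.

We need one rule of calculation. Let $i,j\in J$ and fix $\lambda\in\Q^{\mathcal N}$. If $x_j=x_i+\lambda\cdot\ell+\beta$ as functions of $z$, with $|\beta|\leq CT$, then
\begin{equation}\label{shift}
\Bigl\langle e^{x_j}\prod_eg_e\Bigr\rangle\approx e^\beta\Bigl\langle e^{x_i}\prod_ee^{\lambda_et}g_e\Bigr\rangle .
\end{equation}
If $\lambda$ describes a path from $i$ to $j$, we multiply the approximants by $e^{\lambda_et}$. This turns a standard frame at $j$ into one at $i$ and leaves the argument of $L$ unchanged. The same works if $i=j$ and $\lambda$ is so small that $\theta+\lambda\in\Theta$. The general case consists of one step of the first kind and a fixed number of steps of the second kind.

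\subsection*{Step 3: Cells}
A \emph{cell} $\mathfrak c$ consists of a non-empty $J\subseteq I$ and integers $\kappa_e\in[-T,T]$, one for each edge meeting $J$. We require that the edges with $|\kappa_e|<T$ lie in $J$ and form a connected graph $\mathcal N$ on $J$. For $j\in J$, set
$$w_j(\mathfrak c):=\Bigl\langle e^{x_j}\prod_eu_{\kappa_e}^2\Bigr\rangle\gtrapprox0 .$$
The number of cells is moderate. We claim that
\begin{equation}\label{partition}
L(e^{x_j})\approx\sum_{\mathfrak c\colon j\in J}w_j(\mathfrak c).
\end{equation}
Start with $J=\{j\}$ and all factors equal to $1$. As long as an untreated edge $e$ meets $J$, replace its factor by $\sum_\kappa u_\kappa^2$ and expand. If $e$ leaves $J$ and receives a near factor, add its endpoint to $J$. The process ends with exactly the cells that contain $j$.

Each expansion is additive in the old standard frame. When $e$ receives a near factor, we pass to a new standard frame with $\theta_e=\eta/2$, the other $\theta$ unchanged, and a much smaller $\eta$. Each factor is approximable in the intersection of its old and new windows. Thus the same approximants serve both frames, which proves \eqref{partition}.

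We may treat the edge from $j$ to a given $l$ first. In the window $[0,1]$, the inequality $u_T^2\leq e^{t-T+1}$ then yields
\begin{equation}\label{above}
\sum_{\mathfrak c\colon j\in J,\ \kappa_{(j,l)}=T}w_j(\mathfrak c)\approx\langle e^{x_j}u_T^2\rangle\lessapprox e^{1-T}L(e^{x_l})\leq e^{1-T}.
\end{equation}

\subsection*{Step 4: Void Cells}
To a cell we attach the box $\mathcal B$ whose side for $e$ is $[\kappa_e-1,\kappa_e+1]$, extended to $\pm\infty$ if $\kappa_e=\pm T$. The cell is \emph{void} if no $z$ has $\ell(z)$ within distance $1$ of $\mathcal B$ in the maximum norm. We claim that all weights of a void cell are negligible.

By Farkas' lemma, there is $\lambda\neq0$ such that $\lambda\cdot\ell$ is a constant $\beta$ and
$$\beta<\inf_{t\in\mathcal B}\lambda\cdot t-\|\lambda\|_1 .$$
Only finitely many rational coefficient matrices occur in these infeasible systems. Taking extreme multipliers, we can therefore choose $\lambda$ from a fixed finite set of rational vectors. We scale it so that $|\lambda_e|\leq\eta$, where $2\eta$ is admissible in a standard frame.

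Split $\lambda=\lambda^+-\lambda^-$ into positive and negative parts. The numbers $v^+:=\inf_{\mathcal B}\lambda^+\cdot t$ and $v^-:=\sup_{\mathcal B}\lambda^-\cdot t$ are $O(T)$, and $\beta+v^-<v^+-\|\lambda\|_1$. Multiply approximants of the $u_{\kappa_e}^2$ in the frame for $\eta$ by $e^{\lambda_e^\pm t}$. The results lie in the frame for $2\eta$. As $e^{\lambda^+\cdot\ell}=e^\beta e^{\lambda^-\cdot\ell}$, monotonicity gives
$$e^{v^+}w_j\lessapprox\Bigl\langle e^{x_j}\prod_ee^{\lambda^+_et}u_{\kappa_e}^2\Bigr\rangle\approx e^\beta\Bigl\langle e^{x_j}\prod_ee^{\lambda^-_et}u_{\kappa_e}^2\Bigr\rangle\lessapprox e^{v^+-\|\lambda\|_1}w_j .$$
Hence $w_j\approx0$.

\subsection*{Step 5: The Remaining Cells}
By \eqref{partition},
\begin{equation}\label{sum}
L(f)\approx\sum_{\mathfrak c}\sum_{j\in J}s_jw_j(\mathfrak c).
\end{equation}
Consider a cell that is not void. Choose $z_0$ with $\ell(z_0)$ within distance $1$ of $\mathcal B$, and let $i$ maximize $x_i(z_0)$ over $J$. Choose $\mathcal N_0\subseteq\mathcal N$ such that the linear parts of the $\ell_e$, $e\in\mathcal N_0$, form a basis for those of all $e\in\mathcal N$. With $y:=(\ell_e-\kappa_e)_{e\in\mathcal N_0}$, we have
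$$x_j-x_i=\beta_j+\lambda_j\cdot y\qquad(j\in J).$$
Here the $\lambda_j$ belong to a fixed finite set, and evaluation at $z_0$ shows $-CT\leq\beta_j\leq C$.

For a sum $g(y)$ of products of univariate functions, let $\mu(g)$ be obtained from $w_i$ by inserting these functions as additional factors. By \eqref{shift} and monotonicity,
$$w_j\approx\mu(e^{\beta_j+\lambda_j\cdot y})\lessapprox Cw_i\qquad(j\in J).$$

\noindent\underline{Case 1}: $\kappa_{(i,l)}=T$ for some $l\notin J$. By \eqref{above}, all such cells together contribute $O(R^{-4})$ to \eqref{sum}.

\noindent\underline{Case 2}: $\kappa_{(i,l)}=-T$ for all $l\notin J$. Then $x_l(z_0)-x_i(z_0)\leq2-T$ for these $l$. Every $y$ with $\|y\|_\infty\leq3$ is attained at some $z$ with $|z-z_0|\leq C$. Thus $f(z)\geq0$ implies
$$\sum_{j\in J}s_je^{\beta_j+\lambda_j\cdot y}+C_2R^{-4}\geq0\qquad\text{for }\|y\|_\infty\leq3 .$$
Multiply the left-hand side by $\prod_e\psi(y_e)$, where $\psi\geq0$ is smooth, supported in $(-3,3)$ and equal to $1$ on $[-1,1]$. We obtain a non-negative function $F$ on a torus, and these functions are bounded in $C^\infty$. The operation $F\mapsto F^R$ acts on each univariate factor separately and changes it by a negligible amount. Therefore
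$$\mu(F^R)\approx\sum_{j\in J}s_jw_j+C_2R^{-4}w_i .$$

By Proposition \ref{prop:trig}, $F^R+CR^{-4}$ is a sum of squares of trigonometric polynomials $g=\sum_mg_me^{\ii m\cdot y}$ of degree at most $K_0R$. By Carath\'eodory's theorem, a moderate number of squares suffices, and their coefficients are bounded by Parseval's identity.

We claim $\mu(|g|^2)\gtrapprox0$. Let $p_{e,m}$ approximate $u_{\kappa_e}(t)e^{\ii m_e(t-\kappa_e)}$ in the halved window $\frac12W_e$, where $m_e:=0$ for $e\notin\mathcal N_0$. Then $p_{e,m}\overline{p_{e,m'}}$ approximates the corresponding product in $W_e$. Hence
$$\mu(|g|^2)\approx L\Bigl(\Bigl|e^{x_i/2}\sum_mg_m\prod_ep_{e,m}(\ell_e)\Bigr|^2\Bigr)\geq0 .$$
It follows that $\sum_{j\in J}s_jw_j\gtrapprox-CR^{-4}w_i$.

By \eqref{partition}, the sum of all weights is $\approx1$. So \eqref{sum} gives \eqref{goal2}, and Theorem \ref{A} is proved.\qed

\begin{cor}\label{cor:power}
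For fixed $n,d$ there are $q$ and $C$ such that $\PSD^\eps\subseteq\SOS^{(N)}$ for all multiples $N\geq\exp(C\eps^{-1/4})$ of $q$.
\end{cor}

\begin{proof}
For $f\in\PSD^\eps$, the form $g:=f-\eps|f|$ is non-negative on the positive orthant, and $f-g-\frac\eps2|g|$ has non-negative coefficients. By Theorem \ref{A}, with $q$ even, $f(X_0^N,\ldots,X_n^N)$ is a sum of squares of Laurent polynomials. These are polynomials, since lowest order terms of squares cannot cancel. Finally, $\PSD^\eps$ is invariant under sign changes of the variables.
\end{proof}

\section{Approximation of Convex Semialgebraic Sets}\label{sec:upper}

To deduce Theorem \ref{B}, we first show that semialgebraic sets are almost piecewise linear in logarithmic coordinates. This is a quantitative counterpart of the semilinearity of tropicalizations used in \cite{AGS}.

In this section, subanalytic means globally subanalytic, and distances refer to the maximum norm. We use the preparation theorem of Lion and Rolin \cite{LR}, in the form recalled in \cite[Section 2]{CM}. Given subanalytic functions $F_1,\ldots,F_m$ of $(x,y)\in\R^k\times\R$, their domain splits into finitely many subanalytic cylinders. Each is either a graph over its base or a band with open intervals as fibres. On a band,
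\begin{equation}\label{prep}
F_i=c_i(x)\,|y-\vartheta(x)|^{r_i}\,U_i(\phi(x,y)),\qquad\phi_j=d_j(x)\,|y-\vartheta(x)|^{\rho_j}.
\end{equation}
Here $c_i,d_j,\vartheta$ are subanalytic, the graph of $\vartheta$ misses the band, and the exponents are rational. The map $\phi=(\phi_j)_j$ is bounded, and $U_i$ is analytic and without zeros on the closure of its image.

\begin{lem}\label{lem:linear}
Let $X\subseteq\R^p\times\R^k$ and $F\colon X\to\R^m_{>0}$ be subanalytic. There are $C$ and a finite set of rational matrices with the following property. For all $\tau\in\R^p$ and all $\eps$, the set $\log F(X_\tau)$ is covered by at most $C\eps^{-C}$ polyhedra $\{z\mid Az\leq b\}$ lying in its $\eps$-neighbourhood, with $A$ in the finite set.
\end{lem}

\begin{proof}
It suffices to obtain an $O(\eps)$-neighbourhood. We use induction on $k$. For $k=0$, the set has at most one point. For $k>0$, we prepare $F$ in the last variable. Graphs are covered by the inductive assumption.

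After splitting its base, a band lies on one side of $\vartheta$ and is given by $a(x)<|y-\vartheta(x)|<b(x)$. We may assume that $a$ is positive or identically $0$, that $b$ is finite or identically $\infty$, and that each $d_j$ has constant sign. Let $G$ list the functions $|c_i|,|d_j|,a,b$, omitting those equal to $0$ or $\infty$. Let $Y$ be the set of points
$$(w,t)=(\log G(x),\log|y-\vartheta(x)|)$$
coming from the fibre of the band over $\tau$.

Apply the inductive assumption to $G$. For each resulting polyhedron $\Pi$, set $\Pi':=\{(w,t)\mid w\in\Pi,\ w_a\leq t\leq w_b\}$, dropping a bound if it was omitted from $G$. These polyhedra cover $Y$ and lie within $2\eps$ of it. By \eqref{prep}, there are fixed rational linear maps $\Lambda$ and $\psi_j$ such that, on $Y$,
$$\log F=\Lambda(w,t)+\log|U(\phi)|,\qquad|\phi_j|=e^{\psi_j(w,t)}\quad(d_j\neq0).$$

Each $e^{\psi_j}$ is bounded on $\Pi'$. The conditions $s\eps\leq e^{\psi_j}\leq(s+1)\eps$, for integers $s\geq0$, therefore cut $\Pi'$ into $\eps^{-O(1)}$ polyhedra $\Pi''$. The map $\log|U|$ is Lipschitz on the closure of the image of $\phi$. So, on the points of $Y$ within $2\eps$ of a non-empty $\Pi''$, it is within $C\eps$ of a constant vector $v$. The polyhedra $\Lambda(\Pi'')+v+[-C\eps,C\eps]^m$ are as required. By Fourier--Motzkin elimination, their matrices belong to a fixed finite set.
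\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{B}}]
We may take $\eps$ small, and it suffices to achieve $S\subseteq\conv X[C\eps]$. Split $X$ according to the signs of its coordinates. For each part, discard the zero coordinates, take absolute values and apply Lemma \ref{lem:linear}. To simplify notation, we describe the construction for the part in $\R^n_{>0}$. Let
$$P=\{z\mid b_j\cdot z\leq\beta_j\text{ for all }j\},\qquad b_j\in\Z^n,$$
be one of the polyhedra, and set $z_0:=0$.

\smallskip
\noindent\underline{Step 1}: We move away from the boundary of $P$. Let $D:=1+\log(1/\eps)$. Cut $P$ into $\eps^{-O(1)}$ non-empty pieces $P'$ on which each slack $\beta_j-b_j\cdot z$ is either at least $D$, or confined to an interval of length $\eps$. Call $j$ \emph{loose} in the first case. Let $V$ be the affine space through a point of $P'$ defined by keeping all other slacks constant. Then $P\cap V$ is cut out of $V$ by the loose inequalities. Moreover, $P'$ lies within $C_3\eps$ of
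$$P'':=\{z\in V\mid\pi_j(z)\leq\eps\text{ for all loose }j\},\qquad\pi_j(z):=e^{b_j\cdot z-\beta_j}.$$

\smallskip
\noindent\underline{Step 2}: We define a relaxation. Parametrize $V$ by $\R^k$, using an integer matrix from a fixed finite set. The functions $e^{z_i}$ and $e^{z_i}\pi_j$ become positive multiples of exponentials with exponents in a fixed finite set $\mathcal A\subseteq\Z^k$. Take $N=\exp(O(\eps^{-1/4}))$ as in Theorem \ref{A}. Consider the linear functionals $L$ on the span of the exponentials with exponents in $\conv\mathcal A\cap\frac1N\Z^k$ that are non-negative on squares and satisfy
$$L(e^{z_i}\pi_j)\leq\eps L(e^{z_i})\qquad(0\leq i\leq n,\ j\text{ loose}).$$
The vectors $m=(L(e^{z_i}))_{0\leq i\leq n}$ form a cone $\mathcal C$, which is a spectrahedral shadow of size $O(N^n)$. Point evaluations show that $(1,e^z)\in\mathcal C$ for $z\in P''$.

\smallskip
\noindent\underline{Step 3}: We bound its error. Let $f=\sum c_ie^{z_i}$ be non-negative on $P$, and set $M:=\sum|c_i|e^{z_i}$. On $V\setminus P$, some loose $\pi_j$ exceeds $1$. Hence $f+M\sum_j\pi_j\geq0$ on all of $V$, the sum being over loose $j$. By Theorem \ref{A}, $f+\eps M+(1+\eps)M\sum_j\pi_j$ is SOS. Every $m\in\mathcal C$ therefore satisfies
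$$\sum_ic_im_i+C_4\eps\sum_i|c_i|m_i\geq0 .$$
Let $m$ be strictly positive. By separation, the compact box $\{m\}[C_4\eps]$ meets the closure of the convex cone generated by the $(1,e^z)$, $z\in P$. This cone itself thus contains some $m'$ with $m_i/m_i'=1+O(\eps)$. Rescaling the coordinates, we see that $m$ is a positive combination of vectors $(1,x)$ with $x\in X[C\eps]$.

\smallskip
\noindent\underline{Step 4}: We assemble the pieces. Let $\mathcal C'$ consist of $0$ and all strictly positive $m$ with $e^{-C_3\eps}m'\leq m\leq e^{C_3\eps}m'$ for some $m'\in\mathcal C$. This is again a spectrahedral shadow. Indeed, $m$ is zero or strictly positive exactly if some $\sigma$ satisfies $\bigl(\begin{smallmatrix}m_i&m_j\\m_j&\sigma\end{smallmatrix}\bigr)\succeq0$ for all $i,j$. The cone $\mathcal C'$ contains $(1,e^z)$ for $z\in P'$, and the conclusion of Step 3 holds for it with a larger $C$.

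Restore the signs and the zero coordinates, and let $S$ be the set of $x$ for which $(1,x)$ lies in the sum of all the cones $\mathcal C'$. Then $X\subseteq S\subseteq\conv X[C\eps]$, and $S$ has size $\eps^{-O(1)}N^n$.

\smallskip
For a convex semialgebraic $K$, apply this to the family $(K^\eps)_\eps$ and use $K^\eps[\eps]\subseteq K$. If $K\subseteq\R^n_{\geq0}$, then $K[\eps]$ is convex, which gives the last assertion.
\end{proof}

\begin{rem}
For fixed rational $\eps$, the size in Theorem \ref{B} is uniform over the family. By the Tarski principle, the theorem therefore holds over real closed fields of Puiseux series. For a convex $K$ in the non-negative orthant, the inclusions $K\subseteq S\subseteq K[\eps]$ recover the theorem of \cite{AGS}. They also control the leading coefficients up to $\eps$.
\end{rem}

\section{Lower Bounds for the Block Size}\label{sec:lower}

The proof of Theorem \ref{C} has two parts. Proposition \ref{prop:sparse} converts small blocks into squares with few terms. It starts from the factorization of lifts in \cite{GPT,Sch}, and it is a version, with control of the block size, of the passage to fractional powers in \cite{BKT}. By Lemma \ref{lem:decay}, such squares vary slowly. We then rescale around a point and take Taylor polynomials, as in \cite{BBCP,Sch}. Forms are dehomogenized by $X_0=1$.

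\begin{prop}\label{prop:sparse}
Let $\PSD^\eps\subseteq S\subseteq\PSD$, where $S$ has a description of block size at most $r$. Then every $f\in\PSD^\eps$ is, on $\R^n_{>0}$, a finite sum of squares $g_\iota^2$, where each $g_\iota$ is a linear combination of at most $r$ monomials with rational exponents in $[0,d]^n$.
\end{prop}

\begin{proof}
Restrict the matrices $A_l(f,y)$ to the affine hull of the spectrahedron that they define. Compress each of them to its range at a relative interior point. The system becomes strictly feasible, and no block grows. For each $X\in\R^n_{>0}$, the linear function $(f,y)\mapsto f(X)$ is non-negative on the spectrahedron. Semidefinite duality gives $\beta(X)\geq0$ and $B_l(X)\succeq0$ with
$$f(X)=\beta(X)+\sum_l\operatorname{tr}\bigl(A_l(f,y)B_l(X)\bigr)$$
on the affine hull. We can choose $\beta$ and $B_l$ semialgebraic in $X$. Each trace is the sum of the squared entries of $A_l^{1/2}B_l(X)^{1/2}$. Hence there are spaces $U_1,\ldots,U_s$ of semialgebraic functions, each of dimension at most $r$, such that every $f\in S$ equals $\sum_\iota g_\iota^2$ with $g_\iota\in U_\iota$.

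Let $t_\nu:=(e^\nu,e^{\nu^2},\ldots,e^{\nu^n})$ and $\Omega:=[1,2]^n$. Every polynomial has one fixed sign on the sets $t_\nu\Omega$ for all large $\nu$. This defines a lexicographic ordering of $\R(X)$. The germs of semialgebraic functions along these sets form its real closure (see \cite[Chapter 7]{BCR}). The natural valuation has residue field $\R$, and its value group $\Q^n$ is represented by monomials. So each non-zero germ $g$ has some $b\in\R^\times$ and $\gamma\in\Q^n$ with
$$g(t_\nu X)/(b\,t_\nu^\gamma)\longrightarrow X^\gamma\quad\text{uniformly on }\Omega .$$
By Gaussian elimination, the germs of $U_\iota$ have a basis with pairwise distinct exponents $\gamma$.

Let $f\in\PSD^\eps$. Then $f(X/t_\nu)\in S$, so $f(X)=\sum_\iota g_{\nu,\iota}(t_\nu X)^2$ with $g_{\nu,\iota}\in U_\iota$. The summands are bounded on $\Omega$. The normalized bases converge to linearly independent monomials, so the coefficients in these bases are bounded. Along a subsequence, we obtain $f=\sum g_\iota^2$ on $\Omega$, where each $g_\iota$ has at most $r$ terms. The identity extends analytically to $\R^n_{>0}$. Finally, $g_\iota^2\leq f$ forces all exponents into $[0,d]^n$.
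\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{C}}]
By Hilbert's theorem, there is a non-negative polynomial $\Phi$ in $n$ variables, of degree $2h\leq2d$, that is not SOS. Suppose that the assertion fails. Then there is a sequence $\eps\to0$ with descriptions of block size at most $r=r_\eps\geq2$ such that $\eps^{1/(2h)}\log r\to0$. Along this sequence, choose $\rho\to0$ and $\Xi\to\infty$ with
$$\eps=o(\rho^{2h}),\qquad\log r+\log(1/\rho)=o(\Xi),\qquad\rho\,\Xi\to0 .$$

The polynomials $\rho^{2h}\Phi((X-\mathbf 1)/\rho)$ have bounded coefficients. For a suitable constant $C_5$, it follows that
$$f(X):=\rho^{2h}\,\Phi\Bigl(\frac{X-\mathbf 1}\rho\Bigr)+C_5\,\eps\Bigl(1+\sum_iX_i^{2d}\Bigr)\in\PSD^\eps .$$
Take $g=(g_\iota)_\iota$ from Proposition \ref{prop:sparse} and set
$$H(z):=g(e^z)\prod_{i=1}^n\frac1{\cosh(2dz_i)} .$$
We measure vectors in the Euclidean norm, so that no estimate depends on the number of components. Since $|g|^2=f$, we have $\int|H|^2\leq C$.

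\smallskip
\noindent\underline{Claim 1}: $H$ is uniformly within $o(\rho^h)$ of a real function $H_1$ whose Fourier transform is supported in $[-\Xi,\Xi]^n$.

Apply Lemma \ref{lem:decay} to each component, in the variable $2dz_i$. Integrate over the other variables, use Plancherel's theorem and sum over the components. For $s\geq0$, this gives
$$\int_{|\xi_i|\geq C\log r+s}|\widehat H|^2\leq Ce^{-cs}.$$
The Cauchy--Schwarz inequality on successive shells then yields
$$\int_{\|\xi\|_\infty>\Xi}|\widehat H|=O(e^{-c\,\Xi})=o(\rho^h).$$
We let $H_1$ be the inverse transform of the restriction of $\widehat H$ to $[-\Xi,\Xi]^n$.

\smallskip
\noindent\underline{Claim 2}: $G(y):=\rho^{-h}H_1(\rho y)$ is, on the unit ball, within $o(1)$ of a vector of polynomials of degree at most $h$.

Claim 1 and the definition of $f$ give
$$|G(y)|\leq C(1+|y|)^h\quad\text{on }\R^n,\qquad|G|^2\to\Phi\quad\text{locally uniformly}.$$
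Set $\sigma:=\rho\,\Xi$, and let $\varphi$ be a Schwartz function with $\widehat\varphi=1$ on $[-1,1]^n$. Then $G=G*\sigma^n\varphi(\sigma\,\cdot)$. For $|\alpha|=h+1$ and $|y|\leq1$, we obtain
$$|\partial^\alpha G(y)|\leq C\sigma^{h+1}\int\Bigl(2+\frac{|v|}\sigma\Bigr)^h|\partial^\alpha\varphi(v)|\,dv=O(\sigma).$$
Taylor's formula now proves the claim.

\smallskip
Thus $\Phi$ is a limit of sums of squares of polynomials of degree at most $h$. The cone of these sums is closed, which contradicts the choice of $\Phi$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{D}}]
In the Hilbert cases, we take $N=1$ and $S=\SOS$. In general, $r(\eps)\leq s(\eps)\leq CN(\eps)^n$. Corollary \ref{cor:power} bounds the last of these from above, and Theorem \ref{C} bounds the first from below.
\end{proof}

\end{document}
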